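\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand\Pr{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\CC{{\mathcal C}}
\newcommand\GG{{\mathcal G}}
\newcommand\NN{{\mathcal N}}
\newcommand\OO{{\mathcal O}}
\newcommand\WW{{\mathcal W}}
\newcommand\e{\varepsilon}
\newcommand\om{\omega}
\newcommand\La{\Lambda}

\begin{document}
\title[Continuous transition for the random-bond Potts model]
{Continuity of the phase transition of the random-bond Potts model in $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $q$-state Potts ferromagnet on $\Z^2$, and the random-cluster
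model with any $q\ge1$, with independent identically distributed couplings.
For every non-degenerate law of the couplings for which a transition occurs,
bond dilution included, we prove that the spontaneous magnetization vanishes
at the transition point. At that point the Gibbs state is unique and the
susceptibility is infinite. Previously only the absence of latent heat was
known for general laws, and the vanishing of the magnetization for self-dual
ones. For constant couplings and $q>4$ the magnetization jumps.
\end{abstract}
\maketitle

\section{Introduction}

The planar Potts model is a basic example of a system with a first order
transition. Its spins take values in $\{1,\dots,q\}$ and its Hamiltonian is
\begin{equation}\label{ham}
H(\sigma)=-\sum_{e=\{x,y\}}J_e\,\mathbf 1_{\{\sigma_x=\sigma_y\}},
\end{equation}
where $e$ runs over the edges of $\Z^2$. For constant $J_e$ the transition is
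continuous if $q\le4$, see \cite{DST}. If $q>4$ both the energy and the
magnetization jump, see \cite{DGHMT}.

Suppose now that the $J_e\ge0$ are random. Does the order parameter still
jump? Following \cite{IM}, it was predicted in \cite{IW} and \cite{HB} that in
two dimensions any amount of disorder makes the transition continuous. The
resulting critical points have been studied extensively by physicists, see for
example \cite{CJ}.

Two partial answers are available. Aizenman and Wehr \cite{AW} proved that
there is no latent heat, and Dario, Harel and Peled \cite{DHP} made this
quantitative; on the length scale of the rounding see also \cite{RL}. The
theorem of \cite{AW} concerns the observable to which the disorder is coupled,
here the energy. It does not control the magnetization, because \eqref{ham}
keeps its permutation symmetry. Chayes and Shtengel \cite{CS} combined it with
duality and obtained vanishing magnetization and infinite susceptibility at
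self-dual points. This requires a law of the couplings which is mapped to
itself by duality. A general law, for instance that of the diluted model, has
no such point. For $q=2$ and weak two-valued disorder a description of the
critical interfaces is given in \cite{OA}.

We prove that the magnetization is continuous at the transition for every $q$
and every non-degenerate law. We know of no earlier proof in this generality
for any $q>1$.

The method is the one by which Dirr and Orlandi \cite{DO}, building on
\cite{AW}, show uniqueness of the minimizer of a random nonlocal functional.
One takes the two extremal states of an ordered family and considers the
difference $X$ of their energies. This difference is at most a surface term,
while the disorder moves it by the square root of a volume term. In $d=2$ the
two statements conflict unless the states coincide. For us the extremal states
are the free and the wired random-cluster measures. Their infinite volume
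limits are already known to agree, so we must use the argument in finite
volume, where both terms are of lower order and of unknown size.

We assume that the magnetization is positive at the transition point and
proceed as follows. Under this assumption the wired measure in a large box is
ordered with probability close to one. The free measure is not, since
otherwise order would persist at a higher temperature. There are then two
cases.

In the first case the free measure contains ordered droplets of macroscopic
size with probability bounded below. We use these droplets in place of the
single-site random field. Creating a droplet raises $X$ by the logarithmic cost
of an open circuit at that place, and the surface term is bounded by a sum of
the same costs. Comparing the two shows that the surface term is of order one.
This is impossible, because the two measures look different.

In the second case long defects are rare in both measures. Let $\e_i$ be their
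probability at scale $2^i$, and let $n=2^k$. We show that the density
$\Delta_k$ of edges on which the two measures differ and the surface term
$\tau_k$ satisfy, for every $A>0$,
\begin{equation}\label{two}
\Delta_k\ge c\exp\Big(-C\sum_{i\le k}\e_i^{7/8}\Big),\qquad
\E[\tau_k]\le C_A\,n\exp\Big(-A\sum_{i\le k}\e_i^{7/8}\Big).
\end{equation}
The second bound is the stronger one because a contour can make detours to run
along the defects. The fluctuations of the disorder, on the other hand, force
$\E[\tau_k]/(n\Delta_k)\to\infty$.

Several tools come from elsewhere. The quantity $\tau$ is the analogue of the
surface tension used by Aizenman and Peled \cite{AP} for the random field Ising
model. Absolutely continuous shifts of the disorder are used for that model in
\cite{DX} and \cite{AHP}, and polygons improved scale by scale appear in
\cite{DW}. The distinction between the two cases is modelled on the dichotomy
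of \cite{DST} for constant couplings. The proof given there relies on the
domain Markov property, which is lost after averaging over the disorder.
Crossing estimates are taken from K\"ohler-Schindler and Tassion \cite{KST}.

\section{Notations and Results}

We write $|x|$ for the euclidean norm and $\|x\|$ for the sup norm. Diameters
refer to the sup norm. The box $\La_r(x)=\{y\in\Z^2:\|y-x\|\le r\}$ is
identified with the set of edges joining its points, and $\La_r=\La_r(0)$. In
a configuration $\om$ an edge is open if $\om_e=1$ and closed if $\om_e=0$. A
path of the dual lattice is dual-open if it crosses only closed edges. The
letters $c,C$ denote positive constants which may vary from line to line.

\subsection{The disorder}
The couplings $J_e\in[0,\infty)$ are independent and identically distributed,
with law $\Pr$ and mean $\E$.

\medskip\noindent
{\bf Assumption (H)} $J_e$ is not almost surely constant, and
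$\Pr(J_e>0)>\frac12$.
\medskip

Without the second condition the edges with $J_e>0$ do not percolate and there
is no transition. At inverse temperature $\beta$ we set $p_e=1-e^{-\beta J_e}$.

\subsection{The measures}
Fix $q\ge1$. Let $F$ be a finite set of edges, $p\in[0,1]^F$ and
$b\in\{0,1\}$. Extend $\om\in\{0,1\}^F$ by the value $b$ outside $F$, and let
$k^b(\om)$ be the number of finite clusters which contain an endpoint of an
edge of $F$. The free ($b=0$) and wired ($b=1$) random-cluster measures are
\[
\phi^b_{F,p}(\om)=\frac1{Z^b_F(p)}\,q^{k^b(\om)}
\prod_{e\in F}p_e^{\om_e}(1-p_e)^{1-\om_e}.
\]
We often omit $p$. Their limits as $F$ increases to the whole lattice are
$\phi^0$ and $\phi^1$. The averaged measures are $\Phi^b_F=\E[\phi^b_F]$ and
$\Phi^b=\E[\phi^b]$. The standard properties we need are listed in the
Appendix. With $K_0$ the cluster of the origin, put
\[
\theta(\beta)=\Phi^1(|K_0|=\infty),\qquad \chi(\beta)=\Phi^0(|K_0|),\qquad
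\beta_c=\inf\{\beta:\theta(\beta)>0\}.
\]
For integer $q\ge2$ these are, up to the factor $1-1/q$, the averaged
spontaneous magnetization and the averaged free susceptibility of \eqref{ham}.

\begin{thm}\label{main}
Let $q\ge1$ and assume {\rm(H)}. Then $0<\beta_c<\infty$ and the following
holds.
\begin{itemize}
\item $\theta(\beta_c)=0$, and $\theta(\beta)\to0$ as $\beta\downarrow\beta_c$.
\item For integer $q\ge2$ the Potts model \eqref{ham} has $\Pr$-a.s. a unique
Gibbs state at $\beta_c$.
\item At $\beta_c$ one has
$\limsup_{r\to\infty}r\,\Phi^0(\operatorname{diam}K_0\ge r)>0$. In particular
$\chi(\beta_c)=\infty$, and $\chi(\beta)\to\infty$ as $\beta\uparrow\beta_c$.
\end{itemize}
\end{thm}

\begin{rem}
The law of $J_e$ may have atoms, and no moment condition is imposed. Its
non-degeneracy is used only in Proposition \ref{nocoex}, and cannot be dropped
when $q>4$. The proof gives no rate for the convergence of $\theta(\beta)$.
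\end{rem}

\section{Finite volume states}

From here until the proof of Theorem \ref{main}, the $p_e$ are arbitrary
independent identically distributed variables in $[0,1]$. Lemmas \ref{markov}
and \ref{X} hold for each fixed $p$.

Let $I\subset\La$ be boxes, with $I$ disjoint from the boundary of $\La$. We
denote by $\CC(I,\La)$ the event that an open circuit in $\La$, with no vertex
in $I$, surrounds $I$. We denote by $\CC^*(I,\La)$ the event that no open path
joins $I$ to the boundary of $\La$. Neither event depends on the edges of $I$.
We abbreviate
\[
\CC_r(x)=\CC(\La_r(x),\La_{2r}(x)),\qquad
\CC^*_r(x)=\CC^*(\La_r(x),\La_{2r}(x)),
\]
and omit $x$ when $x=0$. If $x,y$ are neighbours in $2r\Z^2$, circuits
realizing $\CC_r(x)$ and $\CC_r(y)$ must meet, since their interiors overlap
and neither contains the other. So if $\CC_r(x)$ occurs at all sites of a
circuit of $2r\Z^2$, the union of the small circuits contains an open circuit
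surrounding it. We call this {\em gluing}.

\begin{lem}\label{markov}
Let $I\subset\La'\subset\La$ be boxes, and consider the random-cluster measure
in $\La$ with any boundary condition. Conditionally on $\CC(I,\La')$, its
restriction to $I$ dominates that of $\phi^1_{\La'}$. Conditionally on
$\CC^*(I,\La')$, it is dominated by that of $\phi^0_{\La'}$.
\end{lem}

\begin{proof}
Condition on the outermost circuit realizing $\CC(I,\La')$. Inside it we have
the wired measure on a subset of $\La'$ containing $I$, which dominates
$\phi^1_{\La'}$. For the second claim condition on the clusters of the boundary
of $\La'$. What remains carries the free measure on a subset of $\La'$
containing $I$.
\end{proof}

\begin{defin}{\bf The free energy difference.}
For a box $\La$ set
\[
X_\La(p)=\log Z^1_\La(p)-\log Z^0_\La(p),\qquad
D_\La(e)=\phi^1_\La(\om_e)-\phi^0_\La(\om_e)\ge0 .
\]
Let $p^{I,b}$ be equal to $b$ on $I$ and to $p$ elsewhere. The surface term is
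\[
\tau(I,\La)=X_\La(p^{I,1})-X_\La(p^{I,0}).
\]
\end{defin}

The variable $\tau(I,\La)$ depends only on the disorder outside $I$. By (1)
below it bounds the change of $X_\La$ under any modification of $p$ in $I$.

\begin{lem}\label{X}
Let $I\subset\La'\subset\La$ be boxes, and let $p\le p'$ agree outside $I$.
\begin{enumerate}
\item $X_\La$ is increasing in $p$, and a change of one $p_e$ changes it by at
most $\log q$. There is $g_e\ge q^{-2}D_\La(e)$, not depending on $p_e$, such
that raising $p_e$ from $s$ to $t$ raises $X_\La$ by at least $(t-s)g_e$.
\item $X_\La(p')-X_\La(p)\le\min\big\{-\log\phi^0_{\La,p}(\CC(I,\La)),\,
-\log\phi^1_{\La,p'}(\CC^*(I,\La))\big\}$.
\item If the event $A$ depends only on the edges of $I$, then
\[
e^{X_\La(p^{I,0})-X_\La(p)}\phi^0_{\La,p}(A)\le\phi^1_{\La,p}(A)\le
e^{X_\La(p^{I,1})-X_\La(p)}\phi^0_{\La,p}(A).
\]
\item One has
\[
X_{\La'}(p')-X_{\La'}(p)\le\tau(I,\La)-\log\phi^1_{\La,p}(\CC(I,\La'))
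-\log\phi^0_{\La,p'}(\CC^*(I,\La')).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By continuity we may take all parameters in $(0,1)$.

(1) We have $X_\La(p)=\log\phi^0_{\La,p}(q^{k^1-k^0})$. Here $k^0-k^1$ is the
number of clusters of $\om$ which meet the boundary, a decreasing function. So
$X_\La$ is increasing. As a function of $p_e$, $Z^b_\La$ is proportional to
$1-p_e+p_ev^b$, with $v^b\in[1/q,1]$ not depending on $p_e$. Monotonicity gives
$v^0\le v^1$. Raising $p_e$ from $s$ to $t$ raises $X_\La$ by
\[
\int_{v^0}^{v^1}\frac{(t-s)\,dv}{(1-s+sv)(1-t+tv)} .
\]
This lies between $(t-s)(v^1-v^0)$ and $\log(v^1/v^0)\le\log q$. Since
$\phi^b_\La(\om_e)=p_ev^b/(1-p_e+p_ev^b)$, we can take $g_e=v^1-v^0$.

(2) and (4). The function
$f(\om)=\prod_{e\in I}(p_e'/p_e)^{\om_e}((1-p'_e)/(1-p_e))^{1-\om_e}$ is
positive and increasing, and
$Z^b_\La(p')/Z^b_\La(p)=\phi^b_{\La,p}(f)=1/\phi^b_{\La,p'}(1/f)$. The same
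identity holds in $\La'$. Lemma \ref{markov} gives
\begin{align}
\phi^b_{\La,p}(f)&\ge\phi^b_{\La,p}(\CC(I,\La'))\,\phi^1_{\La',p}(f),
\label{fa}\\
\phi^b_{\La,p'}(1/f)&\ge\phi^b_{\La,p'}(\CC^*(I,\La'))\,\phi^0_{\La',p'}(1/f).
\label{fb}
\end{align}
For (2) take $\La'=\La$, with $b=0$ in \eqref{fa} and $b=1$ in \eqref{fb}. For
(4) multiply \eqref{fa} with $b=1$ by \eqref{fb} with $b=0$, and use
$X_\La(p')-X_\La(p)\le\tau(I,\La)$.

(3) For $\eta\in\{0,1\}^I$ let $p^\eta$ be equal to $\eta$ on $I$ and to $p$
elsewhere. The ratio of the wired to the free probability of $\{\om|_I=\eta\}$
is $e^{X_\La(p^\eta)-X_\La(p)}$. Now apply (1).
\end{proof}

We move the disorder in the following way. Let $B_1,\dots,B_m$ be disjoint sets
of edges and let $a_*\in(0,1)$. Let $p^-_i\le p^+_i$ be random elements of
$[0,1]^{B_i}$, such that the mixture of their laws with weights $1-a_*$ and
$a_*$ is the law of $p|_{B_i}$. Let $U_i$ be uniform on $[0,1]$. The pairs
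$(p_i^-,p_i^+)$, the $U_i$ and the disorder outside the $B_i$ are independent.
For $a\in[0,1]$ define $p(a)$ on $B_i$ by
\begin{equation}\label{interp}
p(a)=p^+_i\ \text{ if }U_i\le a,\qquad p(a)=p^-_i\ \text{ if }U_i>a,
\end{equation}
and let $p(a)=p$ elsewhere. Then $p(a)$ increases with $a$, and $p(a_*)$ has
the law of $p$.

\begin{lem}\label{contig}
For every measurable set $A$,
\[
\Pr(p(a)\in A)^2\le\exp\Big(\frac{m(a-a_*)^2}{a_*(1-a_*)}\Big)\Pr(p\in A).
\]
\end{lem}

\begin{proof}
The density of $m$ independent Bernoulli$(a)$ variables with respect to
Bernoulli$(a_*)$ variables has second moment
$\big(1+(a-a_*)^2/(a_*(1-a_*))\big)^m$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Infinite volume states at the transition}

We consider three properties of the law of $p$. Each is required for every
integer $R\ge2$.
\begin{align}
&\lim_{r\to\infty}\Phi^1_{\La_{Rr}}(\CC_r)=1,\tag{W}\\
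&\liminf_{r\to\infty}\Phi^0_{\La_{Rr}}(\CC_r^c)>0,\tag{F}\\
&\lim_{r\to\infty}\Phi^0_{\La_{Rr}}(\CC^*_r)=1.\tag{W$^*$}
\end{align}
We shall see that (F) holds at $\beta_c$ and that $\theta>0$ implies (W). The
main work is to show that (W) and (F) are incompatible.

\begin{lem}\label{criterion}
For each $R\ge2$ there is $\eta_R>0$ with the following property. If
$\Phi^0_{\La_{Rr}}(\CC_r^c)<\eta_R$ for one $r$, then $\Phi^0$-a.s. there is an
infinite cluster and every finite set is surrounded by an open circuit.
\end{lem}

\begin{proof}
Call $x\in2r\Z^2$ bad if $\CC_r(x)$ fails. Given $p$ and the configuration
outside $\La_{Rr}(x)$, this has probability at most
$\phi^0_{\La_{Rr}(x)}(\CC_r(x)^c)$. For disjoint boxes these bounds are
independent random variables. Hence $\ell$ given sites are all bad with
$\Phi^0$-probability at most $\eta_R^{\ell/(R+1)^2}$. For small $\eta_R$ the
Peierls argument yields an infinite path of good sites, and circuits of good
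sites around every finite set. We conclude by gluing.
\end{proof}

\begin{lem}\label{rsw}
For each $\e>0$ there is $\delta>0$ such that, for $R\ge4$ and $r\ge20$,
\begin{enumerate}
\item $\Phi^0_{\La_{(R+10)r}}(\CC_r^c)\ge\e$ implies
$\Phi^0_{\La_{Rr}}(\CC^*_r)\ge\delta$;
\item $\Phi^0_{\La_{Rr}}((\CC^*_r)^c)\ge\e$ implies
$\Phi^0_{\La_{(R+10)r}}(\CC_{2r})\ge\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\om^F)_F$ be the coupling of Lemma \ref{coupling}. Let $F(e)$ be the set
of edges whose midpoint is within sup-distance $(R+5)r$ of the midpoint of $e$,
and put $\hat\om_e=\om^{F(e)}_e$. The law of $\hat\om$ is positively associated
and invariant under the symmetries of $\Z^2$. On $\La_{4r}$ we have
$\om^{\La_{Rr}}\le\hat\om\le\om^{\La_{(R+10)r}}$. Apply Corollary \ref{rswcor}
to $\hat\om$.
\end{proof}

The next proposition excludes the first case described in the Introduction.

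\begin{prop}\label{droplets}
{\rm(W)} and {\rm(F)} together imply {\rm(W$^*$)}.
\end{prop}

\begin{proof}
Suppose that (W$^*$) fails for some $R$. By monotonicity it fails for all
larger $R$. By Lemma \ref{rsw}(2) there are an integer $R_0\ge4$, a number
$\delta_0>0$ and infinitely many $r$ with
$\Phi^0_{\La_{R_0r}}(\CC_{2r})\ge2\delta_0$. We consider only such $r$. The
event
\[
\OO_z=\{p:\ \phi^0_{\La_{R_0r}(z),p}(\CC_{2r}(z))\ge\delta_0\}
\]
is increasing and has probability at least $\delta_0$.

\medskip\noindent\emph{Step 1: Constants.}
By (F) and Lemma \ref{rsw}(1) there is $c_1>0$ such that for all large $\rho$
\begin{equation}\label{c1}
\Pr\big(\phi^0_{\La_{30\rho}}(\CC^*_{3\rho})\ge c_1\big)\ge c_1,\qquad
\Pr\big(\phi^0_{\La_{30\rho}}(\CC_\rho^c)\ge c_1\big)\ge c_1 .
\end{equation}
Put $\delta=c_1/8000$, $N=(R_0+1)^2$, $\kappa=1/(2N)$ and
$C_0=\log(2/\delta_0)$. Choose $K$, and then an integer $M$, so that
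\begin{equation}\label{KM}
\kappa K/8\ge97,\qquad e^{-\kappa K/8}\le\frac{c_1\delta}{4N},\qquad
M\ge\max\{R_0,\,2/\kappa,\,2K/\delta_0\}.
\end{equation}
None of these depends on $r$. Let
\[
\rho=2Mr,\qquad I=\La_{3\rho},\qquad\La'=\La_{6\rho},\qquad
\La=\La_{30\rho},\qquad\tau=\tau(I,\La).
\]

\medskip\noindent\emph{Step 2: The surface bound.}
Set $T(x)=-\log\phi^0_{\La_{6\rho}(x)}(\CC_\rho(x))$. The free and the wired
measure have the same null sets, so (W) gives $\Pr(T(0)=\infty)\to0$. For large
$r$ there is therefore a finite $\lambda=\lambda(r)\ge0$ with
\[
\Pr(T(0)>\lambda)\le\delta\le\Pr(T(0)\ge\lambda).
\]
Consider the $40$ points of $2\rho\Z^2$ with $\|x\|=10\rho$ and the $96$ points
with $\|x\|=24\rho$. Their boxes $\La_{6\rho}(x)$ lie in $\La\setminus I$, and
those of the first ring are disjoint from those of the second. By Lemma
\ref{X}(2), gluing and the FKG inequality, $\tau$ is at most the sum of the
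$T(x)$ over either ring. Hence
\begin{equation}\label{surf}
\Pr(\tau>96\lambda)\le40\delta\cdot96\delta\le c_1\delta/2 .
\end{equation}
In Steps 3 and 4 we prove that for large $r$
\begin{equation}\label{lam}
\lambda\le\lambda_0:=\max\{16M^2C_0,\ \log(2/c_1)\}.
\end{equation}
Assume to the contrary that $\lambda>\lambda_0$.

\medskip\noindent\emph{Step 3: Many costly boxes.}
The first event in \eqref{c1} and the event $\{T(0)\ge\lambda\}$ are
decreasing in $p$. By the Harris inequality and \eqref{surf}, the event
\[
\GG=\{\phi^0_\La(\CC^*_{3\rho})\ge c_1,\ T(0)\ge\lambda,\ \tau\le96\lambda\}
\]
has probability at least $c_1\delta/2$. Let $S$ be the set of $z\in2r\Z^2$ with
$\|z\|=2ri$ for some $M+2\le i\le2M-1$. It consists of at least $M/2$ rings and
has at most $16M^2$ points. For $z\in S$ define
\[
s_z(p)=-\log\phi^0_{\La',p}(\CC_r(z)),\qquad
w_z(p)=\min\{1,\ (s_z(p)-C_0)_+/\lambda\}.
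\]
Both are decreasing in $p$. By gluing and FKG, the sum of the $s_z$ over each
ring is at least $T(0)$. Therefore on $\GG$
\[
\sum_{z\in S}w_z\ge\frac M2-\frac{16M^2C_0}{\lambda}\ge\frac M2-1 .
\]
Split $S$ into its $N$ classes modulo $2(R_0+1)r\Z^2$. There is a class $S'$
for which
\begin{equation}\label{Gp}
\GG'=\GG\cap\Big\{\sum_{z\in S'}w_z\ge\kappa M/2\Big\}
\quad\text{satisfies}\quad\Pr(\GG')\ge\frac{c_1\delta}{2N}.
\end{equation}
The boxes $B_z=\La_{R_0r}(z)$, $z\in S'$, are disjoint and contained in $I$.

\medskip\noindent\emph{Step 4: Creating droplets.}
Let $\mu$ be the law of $p|_{B_z}$ and let $a_*=\delta_0/2$. Put
$\mu^+=\mu(\cdot\,|\,\OO_z)$ and $\mu^-=(\mu-a_*\mu^+)/(1-a_*)$. These are
probability measures whose densities with respect to $\mu$ are increasing and
decreasing respectively. By the Harris inequality and Strassen's theorem they
are the laws of a pair $p^-_z\le p^+_z$. Define $p(a)$ by \eqref{interp} for
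$a_0\le a\le a_*$, where $a_0=a_*-K/M$.

Let $\WW$ be the event that
\[
\phi^1_{\La,p(a_0)}(\CC_{3\rho})\ge\tfrac12\qquad\text{and}\qquad
\phi^1_{\La',p(a_0)}(\CC_r(z))\ge\tfrac12\quad\text{for all }z\in S' .
\]
On $\WW$ the same bounds hold for all $a\ge a_0$. Since
$|S'|(a_*-a_0)^2\le16K^2$, property (W) and Lemma \ref{contig} give
$\Pr(\WW)\to1$ as $r\to\infty$.

We make two observations on $\WW$. First, if $U_z\le a$ then $p(a)\in\OO_z$,
and Lemma \ref{markov} gives
\[
\phi^0_{\La',p(a)}(\CC_r(z))\ge
\phi^0_{\La',p(a)}(\CC_{2r}(z))\,\phi^1_{\La',p(a)}(\CC_r(z))\ge\delta_0/2 .
\]
Thus $w_z(p(a))=0$ when $U_z\le a$. Second, suppose that at time
$U_z\in(a_0,a_*]$ the disorder jumps from $p$ to $p'\in\OO_z$, and let
$B=\La_{2r}(z)$. Parts (2), (1) and (3) of Lemma \ref{X}, in this order, give
\begin{equation}\label{jump}
\begin{split}
X_{\La'}(p')&\ge X_{\La'}((p')^{B,1})+\log\delta_0
\ge X_{\La'}(p^{B,1})+\log\delta_0\\
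&\ge X_{\La'}(p)+\log\frac{\phi^1_{\La',p}(\CC_r(z))}{\phi^0_{\La',p}(\CC_r(z))}
+\log\delta_0\ \ge\ X_{\La'}(p)+s_z(p)-C_0 .
\end{split}
\end{equation}
The jump of $X_{\La'}$ is also nonnegative, so it is at least $\lambda w_z(p)$.

Now define
\[
Y(a)=\sum_{z\in S':\,a_0<U_z\le a}w_z(p(U_z-)),\qquad
V(a)=\int_{a_0}^a\sum_{z\in S':\,U_z>t}w_z(p(t))\,dt .
\]
Condition on the pairs $(p_z^-,p_z^+)$ and on the disorder outside the $B_z$. A
box which has not switched by time $t$ switches at rate $1/(1-t)\ge1$, and
$1-e^{-w}\ge w/2$ for $w\in[0,1]$. So $e^{-Y+V/2}$ is a supermartingale, and
\begin{equation}\label{mart}
\Pr\big(V(a_*)\ge\kappa K/2,\ Y(a_*)\le\kappa K/8\big)\le e^{-\kappa K/8}.
\end{equation}
On $\WW\cap\{p(a_*)\in\GG'\}$, the first observation and the monotonicity of
$w_z$ give $V(a_*)\ge(K/M)(\kappa M/2)=\kappa K/2$. By \eqref{KM}, \eqref{Gp}
and \eqref{mart}, for large $r$ there is an outcome in $\WW$ with
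$p(a_*)\in\GG'$ and $Y(a_*)\ge97$. For this outcome \eqref{jump} and Lemma
\ref{X}(4) give
\[
97\lambda\le X_{\La'}(p(a_*))-X_{\La'}(p(a_0))\le96\lambda+\log(2/c_1).
\]
This contradicts $\lambda>\lambda_0$ and proves \eqref{lam}.

\medskip\noindent\emph{Step 5: Conclusion.}
By \eqref{c1}, \eqref{surf} and \eqref{lam}, with probability at least $c_1/2$
we have both $\phi^0_\La(\CC_\rho^c)\ge c_1$ and $\tau\le96\lambda_0$. Lemma
\ref{X}(3) then gives
$\Phi^1_{\La_{30\rho}}(\CC_\rho^c)\ge\frac12c_1^2e^{-96\lambda_0}$ for
infinitely many $\rho$. This contradicts (W).
\end{proof}

For the second case we introduce the quantities appearing in \eqref{two}.

\begin{defin}\label{defs}
Let $r=2^k$. Let $\Pi^0_k$ be the $\phi^0_{\La_{8r}}$-probability that
$[-4r,4r]^2$ contains an open path of diameter at least $r$. Let $\Pi^1_k$ be
the $\phi^1_{\La_{8r}}$-probability that it contains a dual-open path of
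diameter at least $r$. Let $e_x$ be the edge from $x$ to $x+(1,0)$, and let
$Q_k=[0,r)^2\cap\Z^2$. We set
\begin{gather*}
\e^b_k=\E[\Pi^b_k],\qquad\Sigma^b_k=\sum_{i\le k}(\e^b_i)^{7/8},\qquad
\tau_k=\tau(\La_r,\La_{8r}),\\
D_k(x)=D_{\La_r(x)}(e_x),\qquad\Delta_k=\E[D_k(0)],\qquad
S_k=r^{-2}\sum_{x\in Q_k}D_{\La_{8r}}(e_x).
\end{gather*}
\end{defin}

The variables $D_k(x)$ decrease in $k$. A path as in the definition crosses one
of a bounded number of annuli $\La_{r/4}(z)\setminus\La_{r/8}(z)$. So (W) and
(W$^*$) imply that $\e^0_k$ and $\e^1_k$ tend to $0$.

\begin{prop}\label{nocoex}
If $p_e$ is not almost surely constant, then {\rm(W)} and {\rm(W$^*$)} cannot
both hold.
\end{prop}

\begin{proof}
Assume both and write $n=2^k$. Lemma \ref{lower} gives
$\Delta_k\ge c\,e^{-C_2(\Sigma^0_k+\Sigma^1_k)}$. Apply Lemma \ref{upper} with
$A=2C_2$ and with the $b$ for which $\Sigma^b_k$ is larger. We obtain
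\begin{equation}\label{up}
\E[\tau_k]\le Cn\Delta_k\qquad\text{for all large }k.
\end{equation}

We use \eqref{interp} with the $n^2$ single edges $e_x$, $x\in Q_k$, and with
$a_*=\frac12$. Here $p_e^-$ and $p_e^+$ are the minimum and the maximum of two
independent copies of $p_e$, so that $\gamma=\E[p^+_e-p^-_e]>0$. The variable
$g_e$ of Lemma \ref{X}(1) is independent of $(p_e^-,p_e^+)$. Russo's formula
therefore gives
\[
\frac d{da}\E\big[X_{\La_{8n}}(p(a))\big]\ge
\gamma\sum_{x\in Q_k}\E\big[g_{e_x}(p(a))\big]\ge
\gamma q^{-2}n^2\,\E\big[S_k(p(a))\big].
\]
Fix $K>0$. By Lemma \ref{lower}, $\Pr(S_k<\Delta_k/2)\to0$. By Lemma
\ref{contig} the same is true for $S_k(p(a))$, uniformly in
$\frac12-K/n\le a\le\frac12$. So for large $k$ we have
$\E[S_k(p(a))]\ge\Delta_k/4$ on this interval. Only edges of $\La_n$ are moved,
hence
\[
\E[\tau_k]\ge\E\big[X_{\La_{8n}}(p(\tfrac12))
-X_{\La_{8n}}(p(\tfrac12-\tfrac Kn))\big]\ge\frac{\gamma K}{4q^2}\,n\Delta_k .
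\]
Since $K$ is arbitrary and $\Delta_k>0$, this contradicts \eqref{up}.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{main}.}
The measure $\Phi^1$ lies between Bernoulli percolations with parameters
$\E[p_e/(p_e+q(1-p_e))]$ and $\E[p_e]$. Both tend to $0$ as $\beta\to0$ and to
$\Pr(J_e>0)>\frac12$ as $\beta\to\infty$. So $0<\beta_c<\infty$. At $\beta_c$
the variable $p_e$ is not constant.

Averaged finite volume probabilities are continuous in $\beta$. If (F) failed
at $\beta_c$, the hypothesis of Lemma \ref{criterion} would hold at some
$\beta<\beta_c$ and give $\theta(\beta)>0$. So (F) holds at $\beta_c$. By
Propositions \ref{droplets} and \ref{nocoex}, (W) fails at $\beta_c$.

Suppose that $\theta(\beta_c)>0$. The $\phi^1_p$-probability that an infinite
cluster exists is $0$ or $1$ by tail triviality. It is a translation invariant
function of $p$, so it equals $1$ almost surely. Hence $\Phi^1(\CC^*_r)\to0$.
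The measure $\Phi^1$ is invariant under the symmetries of $\Z^2$, and it is
positively associated by the FKG and Harris inequalities. Corollary
\ref{rswcor} gives $\Phi^1(\CC_r)\to1$. Since $\Phi^1_{\La_{Rr}}$ dominates
$\Phi^1$, (W) holds, a contradiction. Thus $\theta(\beta_c)=0$.

The function $\theta$ is the infimum over $n$ of the $\Phi^1_{\La_n}$-probability
that $0$ is joined to the boundary. These probabilities are continuous and
increasing in $\beta$, so $\theta$ is right continuous. Absence of percolation
in the wired measure implies uniqueness of the Potts Gibbs state, see
\cite{ACCN}.

For the last statement we consider the dual model at $\beta_c$. Its parameters
are again independent, identically distributed and not constant. It satisfies
(F). Otherwise Lemma \ref{criterion} would give, at some $\beta>\beta_c$,
dual-open circuits around every finite set $\Phi^1$-a.s., which is impossible.
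So the dual model violates (W). The dual of its wired measure in a box is a
free primal measure, which is dominated by $\phi^0$. Hence for infinitely many
$r$, with $\Phi^0$-probability at least $c$, one of $Cr$ given vertices belongs
to a cluster of diameter at least $r$. This gives
$\Phi^0(\operatorname{diam}K_0\ge r)\ge c/r$ for these $r$, and so
$\chi(\beta_c)=\infty$. Finally $\chi=\sup_n\Phi^0_{\La_n}(|K_0|)$ is a supremum
of continuous increasing functions of $\beta$, hence left continuous. \qed

\section{Technical Lemmas}

It remains to prove the two bounds in \eqref{two}. Throughout this section we
assume (W) and (W$^*$). We write $\|\cdot\|_8$ for the norm of $L^8(\Pr)$.

\subsection{The lower bound on $\Delta_k$}

\begin{lem}\label{apriori}
The sequence $2^{k/4}\Delta_k$ is unbounded.
\end{lem}

\begin{proof}
Let $\NN^1_r(m)$ be the event that every path of the dual lattice in
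$[-4r,4r]^2$ of diameter at least $r$ crosses at least $m$ open edges. Let
$\NN^0_r(m)$ be the event that every such path of $\Z^2$ contains at least $m$
closed edges. Put $f^b(r,m)=\Phi^b_{\La_{8r}}(\NN^b_r(m)^c)$, so that
$f^b(2^k,1)=\e^b_k$. Let $\eta=16^{-600}$. We claim that for every large $M$
and all $r\ge r_0(M)$
\begin{equation}\label{ren}
f^b(r,m)\le\eta\quad\Longrightarrow\quad f^b(Mr,Mm/600)\le\eta .
\end{equation}
We treat $b=1$. For $b=0$ exchange open with closed and $\CC$ with $\CC^*$.

Work under $\Phi^1_{\La_{8Mr}}$ and consider the sites
$z\in r\Z^2\cap\La_{5Mr}$. By (W), if $r$ is large then all the events
$\CC_{4r}(z)$ occur with probability at least $1-\eta/2$. Call $z$ weak if
$\CC_{4r}(z)$ occurs and the translate by $z$ of $\NN^1_r(m)$ does not. Given
$p$ and the configuration outside $\La_{8r}(z)$, Lemma \ref{markov} bounds the
probability that $z$ is weak by the $\phi^1_{\La_{8r}(z)}$-probability that
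this translate fails. So $\ell$ sites with disjoint boxes $\La_{8r}(z)$ are all
weak with probability at most $\eta^\ell$. Every set of sites has a subset of
proportion at least $1/300$ with disjoint boxes. Hence the probability that
some self-avoiding path of $M$ sites has at least $M/2$ weak sites is at most
$CM^28^M\eta^{M/600}$. This is less than $\eta/2$ for large $M$.

Outside these two exceptional events, take a dual path in $[-4Mr,4Mr]^2$ of
diameter at least $Mr$. The sites within sup-distance $r$ of it contain a
self-avoiding path of $M$ sites. At least $M/600$ of these are not weak and
have disjoint boxes. In each of those boxes the dual path crosses $m$ open
edges. This proves \eqref{ren}.

Let $M$ be a large power of $2$, and let $r_0$ be a large power of $2$ with
$f^0(r_0,1),f^1(r_0,1)\le\eta$. Put $r=2^k=M^ir_0$ and $m=(M/600)^i$. Couple
$\om^0\le\om^1$ with laws $\phi^0_{\La_{8r}}$ and $\phi^1_{\La_{8r}}$. With
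averaged probability at least $\frac12$ we have $\om^b\in\NN^b_r(m)$ for both
$b$. Then every left-right crossing of $\La_r$ contains $m$ edges closed in
$\om^0$. The level sets of the least number of closed edges needed to reach a
vertex from the left side give $m$ edge-disjoint top-bottom crossings which are
dual-open in $\om^0$. Each of them crosses $m$ edges open in $\om^1$. Thus
\[
m^2/2\le\sum_{e\in\La_r}\E[D_{\La_{8r}}(e)]\le Cr^2\Delta_k ,
\]
and $\Delta_k\ge c\,r_0^{-2}\,600^{-2i}$. It suffices to take $M^{1/4}>600^2$.
\end{proof}

\begin{lem}\label{lower}
There are $c,C_2>0$ such that
$\Delta_k\ge c\,e^{-C_2(\Sigma^0_k+\Sigma^1_k)}$ for all $k$. Moreover
$S_k/\Delta_k\to1$ in probability.
\end{lem}

\begin{proof}
Let $r=2^k$ and $x\in Q_k$. Write $u^b_j=\phi^b_{\La_{2^j}(x)}(\om_{e_x})$ and
$\pi=\phi^1_{\La_{4r}(x)}(\CC_r(x)^c)$. Then $\pi\le\Pi^1_k$. We use Lemma
\ref{markov} on $\CC_r(x)$, and on its complement we compare with the free
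measure in $\La_r(x)$. This gives
\[
u^1_{k+2}\ge(1-\pi)u^1_{k+1}+\pi u^0_k\ge u^1_{k+1}-\Pi^1_kD_k(x).
\]
In the same way $u^0_{k+2}\le u^0_{k+1}+\Pi^0_kD_k(x)$. Let $Y_k$ be the average
of $D_k(x)$ over $Q_k$. Subtracting, averaging and using H\"older's inequality
with $0\le\Pi^b_k\le1$, we get
\begin{equation}\label{loss}
\Delta_{k+2}\ge\Delta_{k+1}-\big((\e^0_k)^{7/8}+(\e^1_k)^{7/8}\big)\|Y_k\|_8 .
\end{equation}
For $j\le k$ let $Y_{k,j}$ be the average of $D_{k-j}(x)$ over $Q_k$. Then
$Y_k\le Y_{k,j}$, and $Y_{k,j}$ is the average of $4^j$ translates of
$Y_{k-j}$. These split into a bounded number of independent families. By
\eqref{MZ},
\begin{equation}\label{conc}
\|Y_{k,j}-\Delta_{k-j}\|_8\le C2^{-j}\|Y_{k-j}\|_8 .
\end{equation}
Fix $j$ with $C2^{-j}\le2^{-j/2}$. Then
$\|Y_i\|_8\le\Delta_{i-j}+2^{-j/2}\|Y_{i-j}\|_8$ for $i\ge j$, and
$\|Y_i\|_8\le1$ for all $i$.

Call $k$ a record if $2^{k/4}\Delta_k\ge1$ and
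$2^{k/4}\Delta_k\ge2^{i/4}\Delta_i$ for all $i\le k$. At a record, the number
$B=\max_{i\le k}2^{i/4}\|Y_i\|_8$ satisfies
$B\le2^{j/4}2^{k/4}\Delta_k+2^{-j/4}B$. Hence $\|Y_{k-1}\|_8$ and $\|Y_k\|_8$
are at most $C\Delta_k$, and \eqref{loss} gives
\begin{equation}\label{step}
\Delta_{k+1}\ge\Delta_k\big(1-C(\e^0_{k-1})^{7/8}-C(\e^1_{k-1})^{7/8}\big).
\end{equation}
For large $k$ the last factor exceeds $2^{-1/4}$, so $k+1$ is again a record.
By Lemma \ref{apriori} there are arbitrarily large records. So all large $k$
are records and satisfy \eqref{step}. This proves the lower bound. It also
shows that $\Delta_{k+1}/\Delta_k\to1$ and $\|Y_k\|_8\le C\Delta_k$ for large
$k$.

Finally let $j$ be arbitrary. We have $S_k\le Y_{k,j}$ and
$\E[S_k]\ge\Delta_{k+4}$. By \eqref{conc}, for large $k$,
\[
\E|S_k-\Delta_{k-j}|\le\Delta_{k-j}-\Delta_{k+4}+C2^{-j}\Delta_{k-j}.
\]
Divide by $\Delta_k$, let $k\to\infty$ and then let $j\to\infty$.
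\end{proof}

\subsection{The upper bound on $\tau_k$}

We write the argument for $b=0$. For $b=1$ one replaces $\Z^2$ by the dual
lattice, open by dual-open and $\phi^0$ by $\phi^1$ in the definition of routes,
and keeps the boxes unchanged.

Let $r\ge2$ be a power of $2$ and let $z\in\Z^2$. A {\em shortcut} in the box
$\La_{8r}(z)$ is a pair of vertices $x,y$ of this box which are joined by an
open path in it with $\phi^0_{\La_{8r}(z)}$-probability at least $r^{-6}$. Its
cost is $6\log r$. A {\em route} is a sequence of lattice steps, each of cost
$1$, and of shortcuts. It lies in a set $Q\subset\R^2$ if its steps and the
boxes of its shortcuts do.

For $x,y\in\R^2$ let $d_Q(x,y)$ be the least cost of a route in $Q$ between the
vertices nearest to $x$ and to $y$, with a fixed rule for ties. It depends only
on the disorder in $Q$ and satisfies the triangle inequality. Write
$d(x,y)=d_{U(x,y)}(x,y)$, where $U(x,y)$ is the disc of radius $2|x-y|+2$
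centered at $(x+y)/2$. For $\ell\ge1$ put
\[
\nu(\ell)=\sup_{|x-y|\ge1}\ \frac{\|d(x,y)\|_8}{|x-y|}\,
\min\Big\{1,\frac{|x-y|}{\ell}\Big\}^{1/4}.
\]
This function is nonincreasing. We have $\ell^{-1/4}\le\nu(\ell)\le C$, where
the lower bound comes from a pair of adjacent vertices.

\begin{lem}\label{chain}
There are absolute constants $C_1,C$ with the following property. Let
$L\ge\ell\ge1$, let $Q$ be a disc of radius $L$, and let $Q'$ be the concentric
disc of radius $C_1L$. Then
\[
\Xi=\sup_{x,y\in Q}\big(d_{Q'}(x,y)-\nu(\ell)|x-y|\big)_+
\quad\text{satisfies}\quad\|\Xi\|_8\le C\nu(\ell)L^{3/4}\ell^{1/4}.
\]
\end{lem}

\begin{proof}
Write $\nu=\nu(\ell)$. We use that the maximum of $N$ variables has norm at
most $N^{1/8}$ times the largest norm. All routes below lie in $Q'$ if $C_1$ is
large. Let $t_0$ be a power of $2$ in $[\sqrt{\ell L},2\sqrt{\ell L})$.

Let $x\ne y$ be points of $t_0\Z^2$ within distance $CL$ of $Q$. Cut the
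segment $[x,y]$ into equal pieces of length in $[\ell,2\ell]$. The sum of $d$
over the pieces has mean at most $\nu|x-y|$. By \eqref{MZ} its deviation from
the mean has norm at most $C\nu\sqrt{L\ell}$. There are at most $C(L/\ell)^2$
pairs, so the largest deviation has norm at most $C\nu L^{3/4}\ell^{1/4}$.

We join a general point of $Q$ to $t_0\Z^2$ by rounding its coordinates down to
multiples of $t=1,2,4,\dots,t_0$. The first rounding costs at most
$C\le C\nu\ell^{1/4}$. Between the levels $t$ and $2t$ there are at most
$C(L/t)^2$ possible links, each of norm at most $C\nu t\max\{1,\ell/t\}^{1/4}$.
So the sum over the levels of the most costly link has norm at most
\[
C\nu\sum_{t\le t_0}(L/t)^{1/4}\,t\,\max\{1,\ell/t\}^{1/4}
\le C\nu L^{1/4}t_0^{3/4}\le C\nu L^{3/4}\ell^{1/4}.
\]
Rounding changes $\nu|x-y|$ by at most $C\nu t_0$, which obeys the same bound.
\end{proof}

\begin{lem}\label{detour}
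There are absolute constants $c_3,\e_*>0$ with the following property. If
$r=2^i$ and $\e=\e^b_i$ satisfy $\e\le\e_*$ and $\e^4r\ge1$, then
\[
\nu(\e^{-4}r)\le(1-c_3\e^{3/4})\,\nu(\e^4r).
\]
\end{lem}

\begin{proof}
Put $\ell=\e^4r$, $\nu=\nu(\ell)$ and $L_0=\e^{-1/2}r$. We take $\e_*$ small, so
that $r\ge\e^{-4}$ is large. Let $[x,y]$ be a segment of length
$L\in[L_0,2L_0]$ with unit direction $v$. Let $Q$ be the disc of radius $L$
around its midpoint, and let $Q'$ and $\Xi$ be as in Lemma \ref{chain}. Then
$\|\Xi\|_8\le C\nu r\e^{5/8}$.

With probability at least $\e/2$ we have $\Pi^b_i\ge\e/2$. In that case two
vertices of $\La_{4r}$ at distance at least $r$ are joined with probability at
least $\e/(2(8r+1)^4)\ge r^{-6}$, and so form a shortcut. The law of the
disorder is invariant under quarter turns. Hence, with probability at least
$\e/8$, a given box $\La_{8r}(z)$ contains a shortcut $x',y'$ with
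$(y'-x')\cdot v\ge r/\sqrt2$.

Consider the rectangle of points which project onto the middle third of $[x,y]$
and lie within distance $h=\e^{-1/4}r/10$ of the segment. It contains at least
$c\e^{-3/4}$ disjoint boxes $\La_{8r}(z)$. By independence, the event $E$ that
one of them contains such a shortcut has probability at least $c\e^{1/4}$. On
$E$,
\[
|x-x'|+|y'-y|\le L-r/\sqrt2+3h^2/L\le L-r/2 .
\]
Since $\nu\ge r^{-1/4}$, the cost $6\log r$ of the shortcut is at most
$\nu r/4$. Therefore
\[
d_{Q'}(x,y)\le\nu L-\tfrac14\nu r\,\mathbf 1_E+2\Xi .
\]
As $\e^{5/8}$ is small compared with $\e^{1/4}$ and $r\ge\e^{1/2}L/2$, we obtain
\begin{equation}\label{cell}
\E[d_{Q'}(x,y)]\le\nu L(1-c\e^{3/4}),\qquad\|d_{Q'}(x,y)\|_8\le C\nu L .
\end{equation}

Now let $x,y$ be any points with $t=|x-y|\ge\e^{-4}r/16$. Cut $[x,y]$ into
$N\ge c\e^{-7/2}$ equal pieces of length in $[L_0,2L_0]$. Their discs $Q'$ lie
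in $U(x,y)$ and split into a bounded number of disjoint families. By
\eqref{cell} and \eqref{MZ},
\[
\|d(x,y)\|_8\le\nu t\big(1-c\e^{3/4}+C\e^{7/4}\big)\le\nu t(1-c_3\e^{3/4}).
\]
If $1\le t<\e^{-4}r/16$, the weight of the pair $x,y$ in $\nu(\e^{-4}r)$ is at
most half of its weight in $\nu(\ell)$. Such pairs contribute at most $\nu/2$.
\end{proof}

\begin{lem}\label{upper}
For every $A>0$ there is $C_A$ such that $\E[\tau_k]\le C_A2^ke^{-A\Sigma^b_k}$
for all $k\ge2$ and $b\in\{0,1\}$.
\end{lem}

\begin{proof}
Let $n=2^k$. Cut the boundary of $[-4n,4n]^2$ into $32$ segments of length $n$,
and take an optimal route in the disc $U$ of each segment. These discs lie in
$[-8n,8n]^2$ and avoid $[-n,n]^2$. The total cost has mean at most $32n\nu(n)$.

For $b=0$ we set $p_e=1$ on the lattice steps of these routes. By Lemma
\ref{X}(1) this changes $\tau_k$ by at most $2\log q$ per step. If the two ends
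of each shortcut are joined in its box, there is now an open closed walk which
winds once around $\La_n$, so that $\CC(\La_n,\La_{8n})$ occurs. By Lemma
\ref{X}(2), FKG and monotonicity, the modified $\tau_k$ is at most the total
cost of the shortcuts. For $b=1$ we set $p_e=0$ on the edges crossed by the
steps, and use the second bound in Lemma \ref{X}(2). In both cases
\begin{equation}\label{taunu}
\E[\tau_k]\le Cn\,\nu(n).
\end{equation}

Write $\e_i=\e^b_i$. Fix $i_0$ so large that $\e_i\le\e_*$ for $i\ge i_0$; it
will be increased below. Call $i\in[i_0,k]$ admissible if $\e_i>0$ and the
interval $W_i=[\e_i^42^i,\e_i^{-4}2^i]$ lies in $[1,n]$. Every other
$i\in[i_0,k]$ has $\e_i\le2^{-i/4}$ or $\e_i\le2^{-(k-i)/4}$. So the indices
which are not admissible contribute at most $i_0+C$ to $\Sigma^b_k$.

Select an admissible $j$ with the largest $\e_j$, remove all $i$ for which $W_i$
meets $W_j$, and repeat with the remaining indices. An index $i$ removed by $j$
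has $\e_i\le\e_j$ and $2^{|i-j|}\le\e_i^{-8}$. The sum of $\e_i^{7/8}$ over
these $i$ is therefore at most
\[
\e_j^{13/16}\sum_i2^{-|i-j|/128}\le C\e_j^{13/16}\le\frac{c_3}A\,\e_j^{3/4},
\]
provided $i_0=i_0(A)$ is large. The selected intervals are disjoint and $\nu$ is
nonincreasing. Lemma \ref{detour} now gives
\[
\nu(n)\le C\prod_{j\text{ selected}}(1-c_3\e_j^{3/4})\le C_Ae^{-A\Sigma^b_k},
\]
and we conclude by \eqref{taunu}.
\end{proof}

\section{Appendix}

Here we state the known results used above.

\subsection{Random-cluster measures}
The following facts can be found in \cite[Chapters 3, 4 and 6]{G}. They hold
for $q\ge1$, with the same proofs when the parameters depend on the edge.
\begin{itemize}
\item Random-cluster measures satisfy the FKG inequality and the domain Markov
property.
\item They increase stochastically with $p$ and with the boundary condition. In
particular $\phi^0_F$ increases and $\phi^1_F$ decreases with $F$.
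\item Given the other edges, $e$ is open with probability $\pi_e(\om)=p_e$ if
its endpoints are connected without it, and with probability
$\pi_e(\om)=p_e/(p_e+q(1-p_e))$ otherwise.
\item $\phi^0$ and $\phi^1$ are tail trivial.
\item Planar duality exchanges free and wired boundary conditions, and replaces
$p_e$ by $q(1-p_e)/(p_e+q(1-p_e))$.
\end{itemize}

A measure is positively associated if bounded increasing functions are
nonnegatively correlated. The Harris inequality says that product measures and
Poisson processes have this property; for the latter see
\cite[Chapter 20]{LP}. The next lemma is a form of the usual coupling by
Glauber dynamics, see \cite[Chapter 8]{G}.

\begin{lem}\label{coupling}
There is a family $(\om^F)$, indexed by the finite sets of edges, such that
$\om^F$ has law $\Phi^0_F$ and increases with $F$. Its joint law is positively
associated and covariant under the symmetries of $\Z^2$.
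\end{lem}

\begin{proof}
Attach to each edge $e$ two Poisson processes $N^+_e$ and $N^-_e$ of unit
intensity on $\R\times[0,1]$, all independent of each other and of $p$. Keep the
edges outside $F$ closed. For $e\in F$ and $(t,u)\in N^+_e$, open $e$ at time
$t$ if $u<\pi_e(\om)$. For $(t,u)\in N^-_e$, close it if $u>\pi_e(\om)$. This is
the heat bath dynamics of $\phi^0_{F,p}$.

Start it from the closed configuration at time $-s$. The state at time $0$
increases with $s$, $F$, $p$ and $N^+$, and decreases with $N^-$. Let $\om^F$ be
its limit as $s\to\infty$. Given $p$, its law is $\phi^0_{F,p}$. Positive
association follows from the Harris inequality.
\end{proof}

\subsection{Crossing probabilities}
Let $H(m,n)$ be the event that $[-m,m]\times[-n,n]$ is crossed from left to
right by an open path.

\begin{thm}[{\cite[Theorem 1]{KST}}]
For every $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of
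$[0,1]$ with the following property. Let $\mu$ be a positively associated bond
percolation measure on $\Z^2$, invariant under translations, quarter turns and
reflections. Then $\mu(H(\rho n,n))\ge\psi_\rho\big(\mu(H(n,\rho n))\big)$ for
all $n\ge1$.
\end{thm}

\begin{cor}\label{rswcor}
For each $\e>0$ there is $\delta>0$ such that, for every such $\mu$ and every
$r\ge20$, $\mu((\CC^*_r)^c)\ge\e$ implies $\mu(\CC_{2r})\ge\delta$, and
$\mu(\CC_r^c)\ge\e$ implies $\mu(\CC^*_r)\ge\delta$.
\end{cor}

\begin{proof}
Let $n=\lfloor r/5\rfloor$. A path across $\La_{2r}\setminus\La_r$ crosses one of
four copies of $[-n,n]\times[-30n,30n]$ in the short direction. The theorem then
bounds $\mu(H(30n,n))$ from below. Long crossings of four suitably placed copies
produce $\CC_{2r}$, and we use positive association. The second claim follows in
the same way from the dual configuration.
\end{proof}

\subsection{A moment inequality}
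Suppose that $\xi_1,\dots,\xi_N$ can be split into a bounded number of families,
each made of independent variables. The Marcinkiewicz--Zygmund inequality,
applied to each family, gives
\begin{equation}\label{MZ}
\Big\|\sum_{i=1}^N(\xi_i-\E[\xi_i])\Big\|_8\le C\sqrt N\,\max_i\|\xi_i\|_8 .
\end{equation}

\begin{thebibliography}{99}

\bibitem{ACCN} M. Aizenman, J. T. Chayes, L. Chayes and C. M. Newman,
{\em Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and
Potts models}, J. Stat. Phys. {\bf 50} (1988).

\bibitem{AHP} M. Aizenman, M. Harel and R. Peled, {\em Exponential decay of
correlations in the 2D random field Ising model}, J. Stat. Phys. {\bf 180}
(2020).

\bibitem{AP} M. Aizenman and R. Peled, {\em A power-law upper bound on the
correlations in the 2D random field Ising model}, Comm. Math. Phys. {\bf 372}
(2019).

\bibitem{AW} M. Aizenman and J. Wehr, {\em Rounding effects of quenched
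randomness on first-order phase transitions}, Comm. Math. Phys. {\bf 130}
(1990).

\bibitem{CJ} J. Cardy and J. L. Jacobsen, {\em Critical behavior of random-bond
Potts models}, Phys. Rev. Lett. {\bf 79} (1997).

\bibitem{CS} L. Chayes and K. Shtengel, {\em Critical behavior for 2D uniform
and disordered ferromagnets at self-dual points}, Comm. Math. Phys. {\bf 204}
(1999).

\bibitem{DHP} P. Dario, M. Harel and R. Peled, {\em Quantitative disorder
effects in low-dimensional spin systems}, Comm. Math. Phys. {\bf 405} (2024).

\bibitem{DW} J. Ding and M. Wirth, {\em Correlation length of the
two-dimensional random field Ising model via greedy lattice animal}, Duke Math.
J. {\bf 172} (2023).

\bibitem{DX} J. Ding and J. Xia, {\em Exponential decay of correlations in the
two-dimensional random field Ising model}, Invent. Math. {\bf 224} (2021).

\bibitem{DO} N. Dirr and E. Orlandi, {\em Uniqueness of the minimizer for a
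random nonlocal functional with double-well potential in $d\le2$}, Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire {\bf 32} (2015).

\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V.
Tassion, {\em Discontinuity of the phase transition for the planar
random-cluster and Potts models with $q>4$}, Ann. Sci. \'Ec. Norm. Sup\'er.
{\bf 54} (2021).

\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion, {\em Continuity
of the phase transition for planar random-cluster and Potts models with
$1\le q\le4$}, Comm. Math. Phys. {\bf 349} (2017).

\bibitem{G} G. Grimmett, {\em The Random-Cluster Model}, Springer, 2006.

\bibitem{HB} K. Hui and A. N. Berker, {\em Random-field mechanism in random-bond
multicritical systems}, Phys. Rev. Lett. {\bf 62} (1989).

\bibitem{IM} Y. Imry and S.-K. Ma, {\em Random-field instability of the ordered
state of continuous symmetry}, Phys. Rev. Lett. {\bf 35} (1975).

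\bibitem{IW} Y. Imry and M. Wortis, {\em Influence of quenched impurities on
first-order phase transitions}, Phys. Rev. B {\bf 19} (1979).

\bibitem{KST} L. K\"ohler-Schindler and V. Tassion, {\em Crossing probabilities
for planar percolation}, Duke Math. J. {\bf 172} (2023).

\bibitem{LP} G. Last and M. Penrose, {\em Lectures on the Poisson Process},
Cambridge University Press, 2017.

\bibitem{OA} OpenAI, {\em Quenched $\mathrm{SLE}_3$ universality for the weak
random-bond Ising model}, preprint (2026), github.com/openai/math.

\bibitem{RL} {\em The rounding length of the planar random-bond Potts model},
preprint (2026), arXiv:2612.07742.

\end{thebibliography}
\end{document}
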